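# ON THE HUNGARIAN CONSTRUCTION FOR SAMPLE QUANTILES OF DEPENDENT SEQUENCES

Claude

*Autonomous unpublished manuscript*

For invertible ARMA processes, GARCH(1,1) processes and a wide class of nonlinear autoregressions with smooth innovation densities, we couple the sample quantile process and the empirical process with their Gaussian limit to within $O(n^{-1/2}\log n)$. This is the rate for independent data, and it is optimal. The Bahadur representation cannot give a rate better than $n^{-1/4}$. We show that for a linear process with discrete innovations no Gaussian approximation of the sample quantiles passes that barrier.

**1. Introduction.** Let $(X_k)_{k\in\mathbb Z}$ be a stationary sequence with marginal distribution function $F$, density $f$ and quantiles $\xi_p$. Let $F_n$ be the empirical distribution function of $X_1,\dots,X_n$ and $\xi_{n,p}=\inf\{x:F_n(x)\ge p\}$. We fix $0<p_0<p_1<1$ and study on $[p_0,p_1]$ the empirical and quantile processes
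$$\alpha_n(p)=\sqrt n\,[F_n(\xi_p)-p],\qquad Q_n(p)=\sqrt n\,f(\xi_p)(\xi_p-\xi_{n,p}).$$
Under weak dependence both converge to a centered Gaussian process $G$ with covariance
$$\Gamma(s,t)=\sum_{k\in\mathbb Z}\operatorname{Cov}(\mathbf 1_{X_0\le\xi_s},\mathbf 1_{X_k\le \xi_t}).$$

For independent data, Komlós, Major and Tusnády [18] (KMT) coupled $\alpha_n$ with $G$ at the rate $n^{-1/2}\log n$, and Csörgő and Révész [10] did the same for $Q_n$. The second theorem does not follow from the first by Bahadur's representation $Q_n\approx\alpha_n$ [3], because $\sup|Q_n-\alpha_n|$ has exact order $n^{-1/4}(\log n)^{1/2}$ in probability [17].

For dependent data, Wu [26] pointed to the lack of a Hungarian construction and developed a martingale method instead. It gave sharp Bahadur representations, which Kulik [19] made sharp uniformly in $p$. Gaussian approximations of $\alpha_n$ were obtained with logarithmic rates in [4, 6], with a small polynomial rate in [12], and with the rate $n^{-1/6}$, up to logarithms, for absolutely regular sequences in [13]. Those papers use weaker assumptions than ours and construct a Kiefer process. Approximations of $Q_n$, such as [14], go through the Bahadur representation. Optimal rates are known for partial sums [5, 20, 21], but they concern a fixed finite number of functions.

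We show that both classical rates survive dependence. Say that $(Q_n)$ *has a Hungarian approximation* if for every $\tau>0$ there are a constant $C_\tau$ and, on a richer probability space, copies $G_n$ of $G$ such that
$$\mathbb P\Big[\sup_{p_0\le p\le p_1}|Q_n(p)-G_n(p)|>C_\tau\frac{\log n}{\sqrt n}\Big]=O(n^{-\tau}).\tag{1}$$
The same phrase is used for $(\alpha_n)$. With $\tau=2$, the Borel–Cantelli lemma makes the error $O_{\rm a.s.}(n^{-1/2}\log n)$.

The proof has three parts. First, the sample splits into independent cycles, and a positive fraction of them are single i.i.d. points. The KMT theorem turns these points into Gaussian noise. Second, in the presence of this noise we exchange the cycles one at a time for i.i.d. points and a Gaussian correction, at a cost of $O(n^{-1}\log n)$ counts each. Third, we show that the inverse of $t+G(t)/\sqrt n$ is again Gaussian to the required order.

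Several ideas are borrowed. De Bernardini, Gallesco and Popov [11] used regeneration to compare the empirical measure of a nearly independent Markov chain with an i.i.d. one. Replacing summands inside Gaussian noise is the method of Zhai [27]; see also [7] for Hermite expansions in transport bounds and [20] for smoothing by other blocks. Our regeneration times follow [9, 24]. Merlevède and Rio [21] inverted Brownian motion with drift by means of a Poisson process.

Throughout, $\lambda=\log n$. Constants $C,c>0$ may depend on $\tau$, $p_0$, $p_1$ and the process, but not on $n$. *With high probability* means outside an event of probability $O(n^{-\tau})$. Linear processes are treated in Section 2 and nonlinear ones in Section 3. Section 4 gives an application. The upper bounds are proved in Section 5 and the lower bounds in Section 6.

**2. Linear processes.** Let $X_k=\sum_{i\ge0}a_i\varepsilon_{k-i}$, where $a_0=1$ and the $\varepsilon_k$ are i.i.d. Assume that
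$$\textstyle\sum_i a_iz^i\ \text{ is analytic and has no zeros in a neighborhood of }|z|\le1.\tag{2}$$
Every causal invertible ARMA process satisfies (2).

THEOREM 1. *Assume* (2) *and $\mathbb E|\varepsilon_0|^\alpha<\infty$ for some $\alpha>0$. Let $\varepsilon_0$ have a positive density $f_\varepsilon$ with $f_\varepsilon,f'_\varepsilon,f''_\varepsilon$ bounded. Then $(Q_n)$ and $(\alpha_n)$ have Hungarian approximations. Moreover, for every $c<1/4$ and every coupling with copies $G_n$ of $G$,*
$$\mathbb P\Big[\sup_{p_0\le p\le p_1}|Q_n(p)-G_n(p)|\ge c\,\frac{\log n}{\sqrt n}\Big]\to1,\tag{3}$$
*and the same holds for $\alpha_n$.*

REMARK 1. The moment and derivative conditions are those of Theorem 2 in [26], and infinite variance is allowed. Positivity of $f_\varepsilon$ and (2) are additional. We do not treat polynomially decaying coefficients or extreme quantiles.

REMARK 2. The Gaussian partners of $Q_n$ and $\alpha_n$ are different, as they must be for independent data. As in the classical Brownian bridge theorems, the joint law of the $G_n$ over $n$ is not prescribed.

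Short memory and a smooth marginal law are not enough for (1).

THEOREM 2. *Let $X_k=\sum_{i\ge0}2^{-i-1}\varepsilon_{k-i}$ with $\mathbb P(\varepsilon_k=0)=\mathbb P(\varepsilon_k=1)=1/2$, so that $F$ is uniform. No sequence of Gaussian vectors, whatever their means and covariances, approximates $(Q_n(1/4),Q_n(1/2),Q_n(3/4))$ with error $o_{\mathbb P}(n^{-1/4})$.*

**3. Nonlinear time series.** Let $Y_i=(X_i,X_{i-1},\dots)$, and suppose that $X_{i+1}$ has conditional density $q(x|y)$ given $Y_i=y$. Fix $\alpha\in(0,1]$ and $\rho\in(0,1)$, and put $V(y)=\sum_{j\ge0}\rho^j|y_j|^\alpha$. For a word $w=(x_1,\dots,x_k)$, let $yw$ be the past obtained by appending $x_1,\dots,x_k$ to $y$ in this order. Then $V(yw)=\rho^kV(y)+V(w)$, where $V(w)=\sum_i\rho^{k-i}|x_i|^\alpha$. In the following conditions $K$ is arbitrary, and $C<\infty$ and $r<1$ may depend on $K$.

- **(C1)** $q$ is bounded, and $\inf\{q(x|y):|x|\le K,\ V(y)\le K\}>0$.
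- **(C2)** $\int\inf_{V(y)\le K}q(x|yw)\,dx\ge1-Cr^k$ for all words $w$ of length $k$.
- **(C3)** There is a function $V^*\ge V$ with $\mathbb EV^*(Y_0)<\infty$ and $\mathbb E[V^*(Y_1)|Y_0]\le rV^*(Y_0)+C$.
- **(C4)** $F$ has three bounded derivatives on $[-K,K]$. For $j\ge1$, the derivatives $\partial_x^k\partial_{x'}^{k'}$ of $\Lambda_j(x,x')=\mathbb P(X_0\le x,X_j\le x')$ with $k,k'\le3$ and $k+k'\le4$ are bounded by $Cj^C$ on $[-K,K]^2$.

Derivatives may be taken in the weak sense. The infimum in (C2) is universally measurable, which suffices. For Markov chains of finite order (C2) is automatic.

THEOREM 3. (i) *Under* (C1)–(C3), *$(\alpha_n)$ has a Hungarian approximation.*

(ii) *Under* (C1)–(C4), *so does $(Q_n)$, and* (3) *holds for both processes.*

EXAMPLE 1. Let $X_i=m(Y_{i-1})+\sigma(Y_{i-1})\varepsilon_i$, with $\varepsilon_i$ independent of $Y_{i-1}$, $\inf\sigma>0$ and
$$|m(y)-m(y')|+|\sigma(y)-\sigma(y')|\le C\sum_jr^j|y_j-y'_j|,\qquad r^\alpha<\rho.$$
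Suppose that the second derivatives of $m$ and $\sigma$ in each single coordinate are uniformly bounded. Let $f_\varepsilon>0$, and let $(1+|z|)^k|f_\varepsilon^{(k)}(z)|$ be bounded and integrable for $k=0,1,2$. Then (C1) is clear.

As $y$ ranges over $\{V\le K\}$, the pair $(m,\sigma)(yw)$ stays in a box of side $O(r^k)$. The integral in (C2) is therefore at least $1-Cr^k\int(f_\varepsilon+(1+|z|)|f_\varepsilon'|)$.

For (C4), write $\Lambda_j$ as an integral of a product of $j+1$ conditional densities and differentiate. This gives $O(j^2)$ terms. Each is bounded, because the derivatives of order at most 2 of $q(x|y)$ in $x$ and one coordinate of $y$ are bounded, and those in $y$ are also bounded in $L^1(dx)$. Thus only (C3) needs checking.

EXAMPLE 2. The GARCH(1,1) model $X_i=\sigma_i\varepsilon_i$, $\sigma_i^2=c_0+c_1X_{i-1}^2+c_2\sigma_{i-1}^2$, has this form, with $\sigma^2(y)=c_0/(1-c_2)+c_1\sum_jc_2^jy_j^2$. Let $f_\varepsilon$ be as in Example 1 with some finite moment, and assume the stationarity condition $\mathbb E\log(c_2+c_1\varepsilon_0^2)<0$. Then $\mathbb E(c_2+c_1\varepsilon_0^2)^{\alpha/2}<1$ for small $\alpha$, and (C3) holds with $V^*=V+C\sigma^\alpha$ for large $C$.

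**4. Functionals of sample quantiles.**

COROLLARY 1. *Assume the conditions of Theorem 1 or Theorem* 3(ii). *Let $\mathcal T$ be Lipschitz for the supremum norm on $[p_0,p_1]$, and let $\mathcal T(G)$ have a bounded density. Then*
$$\sup_x|\mathbb P[\mathcal T(Q_n)\le x]-\mathbb P[\mathcal T(G)\le x]|=O(n^{-1/2}\log n).$$

PROOF. By (1) with $\tau=1$, $|\mathcal T(Q_n)-\mathcal T(G_n)|\le C\lambda/\sqrt n$ outside an event of probability $O(1/n)$. □

One example is $\sup_p|Q_n(p)|/\Gamma(p,p)^{1/2}$, the statistic behind simultaneous confidence bands for quantiles. Its limit has a bounded density by Corollary 2.1 of [8].

**5. Proofs of the upper bounds.** Couplings are composed by the gluing lemma without further comment.

5.1. *Some known results.* We use the KMT theorem [18] in two forms. In both the error is $O(\lambda)$ with high probability.

- The centered counting function of $k\le n$ i.i.d. uniform variables can be coupled uniformly with $\sqrt k$ times a Brownian bridge.
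- The first $2n$ centered partial sums of i.i.d. variables with an exponential moment can be coupled with a Brownian motion.

Let $\gamma=N(0,s^2I)$ on $\mathbb R^M$. Let $\Theta$ have i.i.d. standard complex normal coordinates, scaled so that $\mathbb E|\Theta_j|^2=\sigma^2$. For an entire function $A(\theta)=\sum_\nu c_\nu\theta^\nu$ on $\mathbb C^M$ put
$$[\![A]\!]^2=\mathbb E|A(\Theta)|^2=\sum_\nu|c_\nu|^2\nu!\,\sigma^{2|\nu|},\qquad \check A(z)=\sum_\nu c_\nu s^{-|\nu|}He_\nu(z/s),$$
where $He_\nu$ are the Hermite polynomials. If $[\![A]\!]<\infty$ and $2\le\beta\le1+\sigma^2s^2$, Nelson's hypercontractive inequality [23] and the generating function of the $He_\nu$ give
$$\|\check A\|_{L^\beta(\gamma)}\le[\![A]\!],\qquad\int e^{\theta\cdot z}\check A\,d\gamma=e^{s^2\theta\cdot\theta/2}A(\theta).\tag{4}$$
Write $A\ll B$ if each Taylor coefficient of $A$ is at most that of $B$ in modulus. This implies $[\![A]\!]\le[\![B]\!]$.

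Finally we need the superposition principle ([1], Theorem 3.4). Let $(\mu_t)_{0\le t\le1}$ be a weakly continuous family of probability measures on $\mathbb R^M$ that solves $\partial_t\mu_t+\operatorname{div}(b_t\mu_t)=0$, with $\iint|b_t|\,d\mu_t\,dt<\infty$. Then there is a random absolutely continuous path with $z_t\sim\mu_t$ and $\dot z_t=b_t(z_t)$ for almost every $t$.

5.2. *Regeneration.* Choose $0<u_0<p_0$ and $p_1<u_1<1$. Let $\chi:[0,1]\to[0,1]$ be smooth, supported in $(0,1)$ and equal to 1 on $[u_0,u_1]$. Put $\omega_-=(1-\chi)\mathbf 1_{[0,u_0]}$ and $\omega_+=(1-\chi)\mathbf 1_{[u_1,1]}$. Independently over $i$, let $U_i=F(X_i)$ with probability $\chi(F(X_i))$. Otherwise draw $U_i$ from the density proportional to $\omega_-$ or to $\omega_+$, according as $F(X_i)<u_0$ or $F(X_i)>u_1$.

The $U_i$ are uniform, and for $u\in[u_0,u_1]$ we have $U_i\le u$ exactly when $F(X_i)\le u$. By (C1), $f$ is bounded below on compact sets. Hence the conditional density of $U_i$ given the past is bounded by a constant.

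LEMMA 1. *Under* (C1)–(C3) *the following hold.*

- **(R1)** *For some random time $T$, the sequence $(U_{T+i})_{i\ge1}$ is independent of $(T,U_0)$ and is a concatenation of i.i.d. cycles $(U_1^*,\dots,U_\ell^*)$. Both $T$ and $\ell$ have an exponential moment.*
- **(R2)** *$\mathbb P(\ell=t,U^*_{i_1}\in dv_1,\dots,U^*_{i_k}\in dv_k)\le C^k\,dv$ whenever $i_1<\dots<i_k\le t$.*
- **(R3)** *$\mathbb P(\ell=1,U_1^*\in dv)\ge\delta\,dv$ for some $\delta>0$.*

PROOF. Fix a large $K$ and let $q_*(x|w)=\inf_{V(y)\le K}q(x|yw)$. Let $H_i$ be $q(X_i|Y_{i-1})$ times an independent uniform variable. Given the past $\mathcal G_{i-1}$ of the pairs $(X_j,H_j)$, the point $(X_i,H_i)$ is uniform under the graph of $q(\cdot|Y_{i-1})$. Define
$$D_s=\inf\{k\ge1:H_{s+k}>q_*(X_{s+k}|X_{s+1},\dots,X_{s+k-1})\}.$$

Suppose $V(Y_s)\le K$. Given $\mathcal G_s$, the law of the next $k$ pairs restricted to $\{D_s>k\}$ is Lebesgue measure on a set that does not depend on $\mathcal G_s$. So the conditional law of $D_s$ is fixed, and $\mathbb P(D_s=k|\mathcal G_s)\le Cr^k$ by (C2). Also $\delta_0=\mathbb P(D_s=\infty|\mathcal G_s)>0$: use (C1) for the first few steps, with values in $[-1,1]$, and (C2) afterward. Given $\mathcal G_s$ and $D_s=\infty$, the pairs after $s$ have a fixed law $\nu$. The same statements hold at stopping times.

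Call $t\ge1$ *admissible* if $V(X_1,\dots,X_t)\le K(1-\rho^t)$. Let $S_1$ be the first admissible time, and let $S_{k+1}$ be the first admissible time that is at least $S_k+D_{S_k}$. Put $\ell=S_k$ for the first $k$ with $D_{S_k}=\infty$. Then $\{\ell=t\}=E_t\cap\{D_t=\infty\}$, where $E_t$ depends only on the first $t$ pairs.

If $t$ is admissible, appending $X_1,\dots,X_t$ maps $\{V\le K\}$ into itself. Hence on $\{\ell=t\}$ the events $\{D_0=\infty\}$ and $\{D_0>t\}$ coincide. Write $\mathbb P'=\mathbb P(\cdot|V(Y_0)\le K)$. For any event $A$ depending on the first $t$ pairs,
$$\nu\big(\ell=t,\ A,\ (X_{t+i},H_{t+i})_{i\ge1}\in B\big)=\mathbb P'(E_t,\ A,\ D_0>t)\,\nu(B).\tag{5}$$
So under $\nu$ the sequence splits into i.i.d. cycles, once we know that $\ell<\infty$. Define $T$ by the same rule, with admissibility replaced by $V(Y_t)\le K$. The pairs after $T$ have law $\nu$ and are independent of $(T,Y_T)$.

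For the tails, put $V_t^*=V^*(Y_t)$ and $R(v)=(1+rv+C)/(1+v)$. By (C3), $(1+V_k^*)\prod_{t<k}R(V_t^*)^{-1}$ is a supermartingale. The function $R$ is bounded, and $\sup_{v>K/2}R(v)<1$ for large $K$. By Markov's inequality there is $\eta>0$ such that, outside probability $Ce^{-ck}$, at least $\eta k$ times $t\le k$ have $V_t^*\le K/2$. All but a bounded number of these are admissible.

Every admissible time before $\ell$ lies in one of the failed intervals $[S_k,S_k+D_{S_k})$. Their total length has an exponential moment, since $\mathbb E(e^{cD_s};D_s<\infty|\mathcal G_s)<1$ for small $c$. Thus $\ell$ has an exponential moment under $\mathbb P'$, and hence under $\nu\le\mathbb P'/\delta_0$. The same argument applies to $T$. This proves (R1).

By (5), the cycle law on $\{\ell=t\}$ is dominated by $\mathbb P'$, which gives (R2). For $t=1$, (5) shows that $X_1$ has subdensity $q_*(x|\emptyset)\mathbf 1\{|x|^\alpha\le K(1-\rho)\}$ on $\{\ell=1\}$. For large $K$ this dominates $cf$ on a neighborhood of $F^{-1}(\operatorname{supp}\chi)$. So $U_1^*$ has subdensity at least $c'(\chi+\omega_-+\omega_+)=c'$ there, which is (R3). □

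For a function $\varphi$ on $[0,1]$ write $\langle\varphi\rangle=\int\varphi$. The law of large numbers gives $\mathbb E\sum_{i\le\ell}\varphi(U_i^*)=\langle\varphi\rangle\mathbb E\ell$. Define the quadratic forms
$$\Gamma_0(\varphi)=\langle\varphi^2\rangle-\langle\varphi\rangle^2,\qquad\Gamma(\varphi)=\frac1{\mathbb E\ell}\,\mathbb E\Big[\sum_{i\le\ell}(\varphi(U_i^*)-\langle\varphi\rangle)\Big]^2,\qquad\kappa=\Gamma-\Gamma_0.$$
As usual for regenerative sequences ([2], Chapter VI), $\Gamma(\varphi)$ is the long-run variance of $\varphi(U_i)$. It therefore extends the covariance of $G$ to $[0,1]$, and we keep the name $G$ for the extended process. Expanding the square,
$$\mathbb E\ell\cdot\kappa(\varphi)=\mathbb E\sum_{i\ne j\le\ell}\varphi(U_i^*)\varphi(U_j^*)-2\langle\varphi\rangle\,\mathbb E\,\ell\sum_{i\le\ell}\varphi(U_i^*)+\langle\varphi\rangle^2\,\mathbb E\,\ell(\ell+1).\tag{6}$$

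The subdensity in (R2) has $L^2$ norm at most $C^{k/2}\mathbb P(\ell=t)^{1/2}$, which is summable against any power of $t$. So $\kappa$ has a square integrable kernel $\kappa(u,v)$. By (R3),
$$\Gamma\ge\delta_1\Gamma_0,\qquad\delta_1=\delta/(2\mathbb E\ell).\tag{7}$$

LEMMA 2. *Under* (C1)–(C4), *$\kappa(u,v)$ is Lipschitz on $[0,1]^2$.*

PROOF. Let $d_j$ be the density of $(U_0,U_j)$. The cycle length is aperiodic by (R3). Kendall's renewal theorem ([22], Theorem 15.1.1) shows that the law of $U_{T+k}$ converges geometrically in total variation, necessarily to the uniform law. By (R1), $\|d_j-1\|_{L^1}\le Ce^{-cj}$, and $\kappa(u,v)=\sum_{j\ge1}[d_j(u,v)+d_j(v,u)-2]$.

Put $\tilde\Lambda_j(u,v)=\Lambda_j(\xi_u,\xi_v)$. The density $d_j$ is the sum of $\chi(u)\chi(v)\partial_u\partial_v\tilde\Lambda_j$, bounded multiples of $\omega_\pm(u)\omega_\pm(v)$, and fixed multiples of
$$\chi(u)\,\omega_\pm(v)\,\partial_u\!\int\omega_\pm(v')\,\tilde\Lambda_j(u,dv')$$
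and of the analogous terms with the two variables exchanged. After integration by parts the last integral involves only $\tilde\Lambda_j(u,1)=u$ and values of $v'$ in the support of $\chi$. So (C4) gives $\|d_j\|_{W^{2,\infty}}\le Cj^C$. The interpolation inequality $\|\varphi\|_{W^{1,\infty}}\le C\|\varphi\|_{L^1}^{1/4}\|\varphi\|_{W^{2,\infty}}^{3/4}$ now shows that the series for $\kappa$ converges in $W^{1,\infty}$. □

5.3. *Replacing one cycle.* Divide $[0,1]$ into $M$ equal cells and identify vectors in $\mathbb C^M$ with step functions. The forms $\Gamma_0,\Gamma,\kappa$ become matrices, and $\|\kappa\|_{\rm op}\le\|\kappa\|_{L^2}/M$. We use the norm $\|z\|=\max_j|z_1+\dots+z_j|$. Let $N_t$ be the vector of cell counts of the first $t$ terms of the cycle sequence, and $N_t^0$ that of $t$ i.i.d. uniform variables. Let $Z(\Sigma)$ denote a $N(0,\Sigma)$ vector. Different summands are independent.

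We compare a cycle with i.i.d. points rather than with a Gaussian vector. Then all contributions of single cells cancel, and only forms with regular kernels remain.

LEMMA 3. *Assume* (R1)–(R3). *Let $L=\lceil C_1\lambda\rceil$ with $C_1$ large, let $s^2\ge20C_1(2\tau+6)\lambda$, and let $M$ be of order $n/\lambda$. Let $P_0$ be the law of $N_L^0+Z(s^2I+L\kappa)$. Let $P_1$ be the law of a vector that equals*
$$N_\ell+N^0_{L-\ell}+Z(s^2I+(L-\ell)\kappa)$$
*on $\{\ell\le L\}$ and is drawn from $P_0$ otherwise. Then $P_0$ and $P_1$ can be coupled at distance $O(\lambda/n)$ outside an event of probability $O(n^{-\tau-1})$.*

PROOF. Take $\sigma^2=1/(20C_1)$ and $\beta=(2\tau+5)\lambda$, so that (4) applies. Put $g=e^\theta-1$, coordinatewise. The Laplace transform of $P_i$ is $e^{s^2\theta\cdot\theta/2}A_i(\theta)$, where $A_0=(1+\langle g\rangle)^Le^{L\kappa(\theta)/2}$ and
$$A_1-A_0=\mathbb E\Big[\prod_{i\le\ell}(1+g(U_i^*))\,(1+\langle g\rangle)^{L-\ell}e^{(L-\ell)\kappa(\theta)/2}-A_0;\ \ell\le L\Big].$$
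Write $g=\theta+\zeta$, and regard the right side as an entire function $\Psi(\theta,\zeta)$ of two independent vector variables. Its homogeneous parts are multilinear forms. We describe them by their kernels with respect to Lebesgue measure, averaged over cells.

*Step 1: terms of low degree.* Near the origin,
$$\Psi=A_0\,\mathbb E\Big[\prod_{i\le\ell}(1+g(U_i^*))\,(1+\langle g\rangle)^{-\ell}e^{-\ell\kappa(\theta)/2}-1;\ \ell\le L\Big].$$
A measure of mass $\epsilon$ on $[0,1]^k$ has cell-averaged kernel at most $M^k\epsilon$. So for large $C_1$, dropping the restriction $\ell\le L$ changes the kernels of degree at most 3 in this expectation by $O(n^{-2})$. In the same way (6) and (R2) bound the kernel of $\kappa$ by $CL^3$.

Without the restriction, the linear term of the expectation vanishes. By (6) its quadratic term is $\frac12\mathbb E\ell\,[\kappa(g)-\kappa(\theta)]$. Its cubic term has a kernel bounded in $L^2$, by the argument following (6). Hence, up to forms with kernels $O(1/n)$:

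- $\Psi$ has no linear term;
- its quadratic term is $\frac12\mathbb E\ell\,[\kappa(\theta+\zeta)-\kappa(\theta)]$, which vanishes at $\zeta=0$;
- the cubic term of $\Psi(\theta,0)$ has a kernel bounded in $L^2$.

For all degrees together, (R2) gives the majorant
$$\Psi\ll(L+1)(1+C\langle\theta\rangle+C\langle\zeta\rangle)^L\exp(L^5\langle\theta\rangle^2).\tag{8}$$

*Step 2: the flux.* Now set $\zeta=e^\theta-1-\theta$ and $h=\zeta/\theta$, coordinatewise. Define
$$B_j(\theta)=h_j\int_0^1(\partial_{\zeta_j}\Psi)(\theta,t\zeta)\,dt+\int_0^1(\partial_{\theta_j}\Psi)(t\theta,0)\,dt.$$
Since $\Psi(0,0)=0$, we have $A_1-A_0=\sum_j\theta_jB_j$. We claim that
$$[\![B_1+\dots+B_k]\!]\le C\lambda/n\quad(k\le M),\qquad[\![A_i-1]\!]=o(1).\tag{9}$$

The sum $B_1+\dots+B_k$ is a series of multilinear forms whose arguments are taken from $\theta,\zeta,h$. Each argument is, coordinatewise, an entire function vanishing at 0. By rotation invariance of $\Theta$, two products of such coordinates are orthogonal unless they involve the same set of cells.

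A bilinear form with kernel $a$ thus has $[\![\cdot]\!]$-norm at most $C\|a\|_{L^2}/M$. Forms with at most two arguments come from terms of $\Psi$ of degree at most 2 that contain $\zeta$, and from terms of $\Psi(\theta,0)$ of degree at most 3. By Step 1, these are bilinear forms with kernels bounded in $L^2$, apart from forms with kernels $O(1/n)$. They contribute $O(1/M)=O(\lambda/n)$.

For the remaining forms put $R=n^{0.35}$. Differentiate (8), multiply every argument by $R$, and use $\theta,\zeta,h\ll g$. This shows that the sum of the forms with three or more arguments is
$$\ll R^{-3}L^{C}(1+CR\langle g\rangle)^{L+1}\exp(L^5R^2\langle\theta\rangle^2).\tag{10}$$
By the orthogonality above and Hölder's inequality,
$$\mathbb E|\langle g(\Theta)\rangle|^{2k}\le M^{-k}k^k\,\mathbb E|e^{\Theta_1}-1|^{2k}\le M^{-k}k^k4^k(1+e^{k^2\sigma^2}).$$
For $k=2L+2$ this gives $\|\langle g(\Theta)\rangle\|_{L^{2k}}\le C\lambda n^{-0.45}$. Thus $(1+CR\langle g(\Theta)\rangle)^{L+1}$ is bounded in $L^4$. So is the exponential factor in (10), because $\langle\Theta\rangle$ is complex normal with variance $\sigma^2/M$ and $L^5R^2/M\to0$. Hence (10) has norm $O(L^Cn^{-1.05})$. The same argument with $R^{-1}$ in place of $R^{-3}$ bounds $[\![A_i-1]\!]$. This proves (9).

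*Step 3: transport.* By (4), $P_i$ has density $\pi_i=\check A_i$ with respect to $\gamma$, and the vector field $v=(\check B_j)_j$ satisfies
$$\int\varphi\,(\pi_1-\pi_0)\,d\gamma=\int\nabla\varphi\cdot v\,d\gamma.$$
This holds first for $\varphi=e^{\theta\cdot z}$ and then, by Fourier inversion, for all test functions. Put $\pi_t=(1-t)\pi_0+t\pi_1>0$. The measures $\pi_t\gamma$ solve the continuity equation with velocity $v/\pi_t$. Let $z_t$ be the path given by the superposition principle.

Let $E$ be the set where $\|v\|>C'\lambda/n$ or $\min(\pi_0,\pi_1)<1/2$. For large $C'$, (4), (9) and Markov's inequality give $\gamma(E)\le(M+2)e^{-\beta}$. Outside $E$ the path has speed at most $2C'\lambda/n$. Its expected length inside $E$ is $\int_E\|v\|\,d\gamma$. Since $\int\|v\|^2d\gamma\le M(C\lambda/n)^2\le1$, this is at most $\gamma(E)^{1/2}\le n^{-\tau-2}$. The length inside $E$ therefore exceeds $1/n$ with probability at most $n^{-\tau-1}$, and $(z_0,z_1)$ is the required coupling. □

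5.4. *The empirical process.* Let $\hat F_n$ be the empirical distribution function of $U_1,\dots,U_n$.

PROPOSITION 1. *Let $(U_i)$ be any stationary sequence with uniform marginals that satisfies* (R1)–(R3). *There is a coupling with $G$ such that, with high probability,*
$$\sup_{0\le u\le1}|\hat F_n(u)-u-G(u)/\sqrt n|\le C\lambda/n.\tag{11}$$

PROOF. Write $\approx$ for the existence of a coupling at distance $O(\lambda)$ with high probability. This relation is preserved by adding a common independent vector. Put $\delta_2=\delta_1/3$. Fix an integer $J\ge\max(2,2\|\kappa\|_{L^2}/\delta_2)$ and let $m=\lfloor n/J\rfloor$. Choose $M$ of order $n/\lambda$ such that $s^2=\delta_2n/(2M)$ satisfies the condition of Lemma 3. Then $m\|\kappa\|_{\rm op}\le s^2$.

We first show by induction on $t\le m$ that $N_t+Z(2s^2I)$ and $N_t^0+Z(2s^2I+t\kappa)$ can be coupled at distance $C\lambda(1+t/n)$ outside probability $C(t+1)n^{-\tau-1}$.

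For $t\le L$ the count vectors are within $L$ of each other. Couple the Gaussian vectors through the square roots of their covariances. These roots differ by at most $L\|\kappa\|_{\rm op}/(2s)$ in operator norm, so each partial sum of the difference has standard deviation $O(L/\sqrt n)$.

For $t>L$, discard the event $\{\ell>L\}$, which has probability $O(n^{-\tau-1})$. Condition on the first cycle and apply the induction hypothesis to the remaining $t-\ell$ terms. We arrive at
$$\big[N_\ell+N^0_{L-\ell}+Z(s^2I+(L-\ell)\kappa)\big]+\big[N^0_{t-L}+Z(s^2I+(t-L)\kappa)\big].$$
The second bracket is independent of the first and has a fixed law. Lemma 3, applied to the first bracket, completes the induction.

Take $t=m$ and apply the map that subtracts from a vector the mean of its coordinates; denote it by a tilde. It has norm at most 2, leaves the covariance $\kappa$ unchanged, and turns the covariance $2s^2I$ into $\delta_2n\Gamma_0$. The KMT theorem gives $\tilde N_m^0\approx Z(m\Gamma_0)$. Hence
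$$\tilde N_m+Z(\delta_2n\Gamma_0)\approx Z(m\Gamma)+Z(\delta_2n\Gamma_0).\tag{12}$$

It remains to find the noise inside the sample. By (R3) we can mark each cycle with probability $\delta$, in such a way that marked cycles have length 1 and carry i.i.d. uniform values independent of everything else. Outside probability $Ce^{-cn}$, the first $m$ terms contain at least $m'=\lfloor\delta_1m\rfloor$ marked cycles. Applying KMT to $m'$ of them gives $\tilde N_m\approx S+Z(m'\Gamma_0)$ for some independent vector $S$. By (7), $Z(m\Gamma)$ also has this form.

Let $S'$ be a sum of $J-1$ independent vectors, each distributed as $\tilde N_m$ or as $Z(m\Gamma)$. Since $(J-1)m'\ge\delta_2n$, we have $S'\approx S''+Z(\delta_2n\Gamma_0)$ for some independent $S''$. Now (12) yields
$$\tilde N_m+S'\approx\tilde N_m+Z(\delta_2n\Gamma_0)+S''\approx Z(m\Gamma)+Z(\delta_2n\Gamma_0)+S''\approx Z(m\Gamma)+S'.$$
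After $J$ such replacements, a sum of $J$ independent copies of $\tilde N_m$ is $\approx Z(Jm\Gamma)\approx Z(n\Gamma)$.

Cut $J$ blocks of length $m$ from $(U_i)$. The first starts after $T$, and each later block starts with the first new cycle after its predecessor. The blocks are independent with count vectors distributed as $N_m$. With high probability their union differs from $U_1,\dots,U_n$ in $O(\lambda)$ points. This proves (11) at the endpoints of the cells.

Inside a cell, $\hat F_n$ is monotone and $u$ varies by $1/M=O(\lambda/n)$. Also $\operatorname{Var}[G(u)-G(u')]\le C|u-u'|$, so with high probability $G$ oscillates by $O(\sqrt{\lambda/M})=O(\lambda/\sqrt n)$ in every cell. □

5.5. *The quantile process.* Let $\hat\xi_n$ be the quantile function of $\hat F_n$ and $\hat Q(p)=\sqrt n\,[p-\hat\xi_n(p)]$.

PROPOSITION 2. *Assume in addition that $\kappa(u,v)$ is Lipschitz. Then there is a copy $G'$ of $G$ such that $\sup_{p\le p_1}|\hat Q(p)-G'(p)|\le C\lambda/\sqrt n$ with high probability.*

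PROOF. *Step 1: innovations.* We use the representation of Hitsuda [15]. On $[0,u_1]$ the covariance of $G$ is $s\wedge t+\int_0^s\int_0^tk$, where $k=\kappa-1$. By (7), $I+k\ge\delta_1(1-u_1)$ as an operator on $L^2[0,t]$ for every $t\le u_1$. So
$$l(t,s)+\int_0^tl(t,x)k(x,s)\,dx=k(t,s),\qquad0\le s\le t,$$
has a solution bounded in $L^2(ds)$. The equation then shows that $l$ is bounded and Lipschitz in $s$, uniformly in $t$.

Put $h(t)=\int_0^tl(t,s)\,dG(s)$ and $W(t)=G(t)-\int_0^th$. For $s<t$ the equation gives $\mathbb E\,h(t)G(s)=\int_0^sk(t,x)\,dx=\partial_t\,\mathbb E\,G(t)G(s)$. Hence the increments of $W$ are independent of the past of $G$. Its quadratic variation is $t$, so $W$ is a Brownian motion in the filtration of $G$. Integration by parts shows that $\sup|h|\le C\sup|G|$ and that
$$G=W+\mathcal LG,\qquad\mathcal Lu(t)=\int_0^t\phi_t(x)u(x)\,dx,\qquad|\phi_t|\le C.\tag{13}$$
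Here $\mathcal Lu(t)=\int_0^t[l(x,x)u(x)-\int_0^x\partial_sl(x,s)u(s)\,ds]\,dx$ is Lipschitz with constant $C\sup|u|$.

All estimates below hold with high probability. In particular (11) holds, the suprema of $|G|$, $|h|$ and $|\hat Q|$ are $O(\sqrt\lambda)$, and $\hat\xi_n(p_1)\le u_1$. Stochastic integrals refer to the filtration of $G$ alone.

*Step 2: a time change.* Let $\psi(t)=t+n^{-1/2}\int_0^th$, with $h$ truncated at $\pm\sqrt n/2$. The formula $\tilde W(\psi(t))=\int_0^t\sqrt{\psi'}\,dW$ defines a Brownian motion $\tilde W$, which we extend to $[0,2]$. The martingale $\int(\sqrt{\psi'}-1)\,dW$ has quadratic variation $O(\lambda/n)$. By the exponential martingale inequality it is $O(\lambda/\sqrt n)$. So (11) becomes
$$\hat F_n(t)=\psi(t)+n^{-1/2}\tilde W(\psi(t))+O(\lambda/n),\qquad t\le u_1.$$

Apply KMT twice. First couple $\tilde W$ with a unit Poisson process $\Pi$, and then couple the arrival times $S_j$ of $\Pi$ with a Brownian motion $W'$, so that
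$$\Pi(nx)=nx+\sqrt n\,\tilde W(x)+O(\lambda),\qquad S_j=j-\sqrt n\,W'(j/n)+O(\lambda)$$
for $x\le2$ and $j\le2n$. There are no ties, so $\hat F_n(\hat\xi_n(p))=p+O(1/n)$, and therefore $\Pi(n\psi(\hat\xi_n(p)))=np+O(\lambda)$. Thus $n\psi(\hat\xi_n(p))$ lies between two arrival times whose indices are $np+O(\lambda)$. The modulus of continuity of $W'$ gives
$$\psi(\hat\xi_n(p))=p-W'(p)/\sqrt n+O(\lambda/n).$$
Since $|\mathcal LG(\hat\xi_n(p))-\mathcal LG(p)|\le\sup|h|\sup|\hat Q|/\sqrt n$, we obtain
$$\hat Q=W'+\mathcal LG+O(\lambda/\sqrt n)\quad\text{on }[0,p_1].\tag{14}$$

*Step 3: $\mathcal L\hat Q$ is close to $\mathcal LG$.* This is a form of Vervaat's observation [25] that integration removes the Bahadur remainder. Fix $t\le p_1$, extend $\phi_t$ by zero, and put $\Phi(y)=\int_y^\infty\phi_t$. This function is Lipschitz and vanishes for $y\ge t$. Integration by parts gives $\mathcal LG(t)=\int_0^{u_1}\Phi\,dG$.

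Let $\Xi(x)=x+G(x)/\sqrt n$. Since $x<\hat\xi_n(p)$ exactly when $\hat F_n(x)<p$, Fubini's theorem and (11) give
$$\mathcal L\hat Q(t)=\sqrt n\int_0^1[\Phi(x)-\Phi(\hat F_n(x))]\,dx=\sqrt n\int_0^{u_1}[\Phi(x)-\Phi(\Xi(x))]\,dx+O(\lambda/\sqrt n).$$
Apply Itô's formula to a primitive of $\Phi$, and use $\Xi(u_1)\ge t$. This gives $\int_0^{u_1}\Phi\,dx=\int_0^{u_1}\Phi(\Xi)\,d\Xi+O(1/n)$. Therefore
$$\mathcal L\hat Q(t)-\mathcal LG(t)=\int_0^{u_1}[\Phi(\Xi(x))-\Phi(x)]\,(dW+h\,dx)+O(\lambda/\sqrt n).$$
The integrand is $O(\sqrt{\lambda/n})$, so the exponential inequality bounds the right side by $O(\lambda/\sqrt n)$. A union bound over $t\in n^{-1}\mathbb Z$ and the Lipschitz property make this uniform in $t$.

By (14), $(I-\mathcal L)\hat Q=W'+O(\lambda/\sqrt n)$. The Volterra operator $I-\mathcal L$ has a bounded inverse in the supremum norm. By (13), $G'=(I-\mathcal L)^{-1}W'$ is a copy of $G$, and the proposition follows. □

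5.6. *Proofs of the theorems.* The bound (3) is deferred to Section 6.

PROOF OF THEOREM 3. On $[p_0,p_1]$ we have $\hat F_n(p)=F_n(\xi_p)$, so (i) follows from Lemma 1 and Proposition 1. With high probability $\hat\xi_n(p)=F(\xi_{n,p})$ on this interval. Taylor's formula gives
$$\sup|Q_n-\hat Q|\le C\sup\hat Q^2/\sqrt n=O(\lambda/\sqrt n).\tag{15}$$
Lemma 2 and Proposition 2 now give (1). □

PROOF OF THEOREM 1. We check (C1)–(C4), and may assume $\alpha\le1$. Let $\sum b_jz^j=1/\sum a_jz^j$. By (2), $|a_j|+|b_j|\le Cr^j$ for some $r<1$. Choose $\rho\in(r^\alpha,1)$. Then
$$q(x|y)=f_\varepsilon\Big(x+\sum_{j\ge1}b_jy_{j-1}\Big),$$
and (C1) is clear.

If $V(y)\le K$, the contribution of $y$ to the argument of $f_\varepsilon$ in $q(x|yw)$ is at most $\eta=Cr^k$. Condition (C2) follows from
$$\int\inf_{|s|\le\eta}f_\varepsilon(x+s)\,dx\ge1-\int\min(f_\varepsilon,C\eta)\ge1-C\eta^{\alpha/(1+\alpha)}.$$
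Condition (C3) holds with $V^*(Y_i)=C\sum_j\rho^j|\varepsilon_{i-j}|^\alpha$, which is a function of $Y_i$ by invertibility.

Finally write $X_0=\varepsilon_0+A$ and $X_j=\varepsilon_j+a_j\varepsilon_0+B$, where $(A,B)$ is independent of $(\varepsilon_0,\varepsilon_j)$. With $F_\varepsilon$ the distribution function of $\varepsilon_0$,
$$\partial_x\Lambda_j=\mathbb E\,f_\varepsilon(x-A)F_\varepsilon(x'-a_j(x-A)-B),\qquad\partial_{x'}\Lambda_j=\mathbb E\,\mathbf 1_{X_0\le x}f_\varepsilon(x'-a_j\varepsilon_0-B),$$
and $f(x)=\mathbb Ef_\varepsilon(x-A)$. Further differentiation gives (C4). □

**6. The sharpness of the results.**

PROOF OF (3). For the i.i.d. empirical process, this monotonicity argument and the constant $1/4$ are in [16]. Let $\Delta=\lambda/(2n)$ and divide $[p_0,p_1]$ into consecutive intervals of length $\Delta$. By (13), $G$ is a Brownian motion plus a Lipschitz function. So its largest and smallest increments over these intervals are
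$$\pm(1+o_{\mathbb P}(1))\sqrt{2\Delta\log(1/\Delta)}=\pm(1+o_{\mathbb P}(1))\lambda/\sqrt n.$$
By monotonicity, every increment of $\hat Q$ is at most $\sqrt n\Delta=\lambda/(2\sqrt n)$, and every increment of $\alpha_n$ is at least $-\lambda/(2\sqrt n)$. Also $\sup|\hat Q|=O_{\mathbb P}(1)$ by Proposition 2, so (15) gives $\sup|Q_n-\hat Q|=O_{\mathbb P}(n^{-1/2})$. For either process, twice the uniform error is thus at least $(1/2-o_{\mathbb P}(1))\lambda/\sqrt n$. □

PROOF OF THEOREM 2. Let $\mathcal Bu=u(1/4)-2u(1/2)+u(3/4)$. The numbers of occurrences of 01 and of 10 in a binary word differ by at most one. Hence $\mathcal B\alpha_n=O(n^{-1/2})$. Define the local processes
$$w_{n,j}(t)=n^{1/4}[\alpha_n(j/4+t/\sqrt n)-\alpha_n(j/4)],\qquad j=1,2,3.$$
Since $X_{k-1}=2X_k \bmod 1$, we have $w_{n,2}(t)=w_{n,1}(t/2)+w_{n,3}(t/2)+O(n^{-1/4})$. Also $Q_n(p)=\alpha_n(\xi_{n,p})+O(n^{-1/2})$. With $T_{n,j}=-Q_n(j/4)$, it follows that
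$$n^{1/4}\mathcal BQ_n=\sum_{j=1,3}\big[w_{n,j}(T_{n,j})-2w_{n,j}(T_{n,2}/2)\big]+o_{\mathbb P}(1).\tag{16}$$

We claim that $(\alpha_n(j/4))_j$, $w_{n,1}$ and $w_{n,3}$ converge jointly, locally uniformly in $t$, to $(G(j/4))_j$ and two independent two-sided Brownian motions $w_1,w_3$ that are independent of $G$.

For intervals $I,I'$ we have $\mathbb P(X_k\in I'|X_0)=|I'|+O(2^{-k})$, and so
$$|\operatorname{Cov}(\mathbf 1_I(X_0),\mathbf 1_{I'}(X_k))|\le C\min(2^{-k}|I|,|I'|).$$
Suppose that $I$ and $I'$ shrink to points of $\{1/4,3/4\}$ and that $k\ge1$ is fixed. Then $\{X_0\in I,X_k\in I'\}$ is eventually empty, because doubling never brings $1/4$ or $3/4$ back to this set. By dominated convergence, the local processes have the stated limiting covariances. Their covariances with the $\alpha_n(j/4)$ are $O(n^{-1/4}\lambda)$.

Truncating $X_k$ after $m=\lceil8\log_2n\rceil$ digits has a negligible effect and makes the sequence $m$-dependent. For the normalized summands, $m^2$ times the sum of the third absolute moments is $O(m^2n^{-1/4})$. The central limit theorem for $m$-dependent arrays therefore gives finite-dimensional convergence. For $|t-t'|\ge n^{-1/3}$,
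$$\mathbb E|w_{n,j}(t)-w_{n,j}(t')|^4\le C|t-t'|^2+Cm^3n^{-1/2}|t-t'|\le C'|t-t'|^2.$$
This gives tightness on a grid of mesh $n^{-1/3}$. Monotonicity of $F_n$ fills in the grid with an error $O(n^{-1/12})$, and the claim follows.

By monotonicity the claim also gives $T_{n,j}=-\alpha_n(j/4)+o_{\mathbb P}(1)$. So (16) converges in distribution to $\sum_{j=1,3}[w_j(T_j)-2w_j(T_2/2)]$, where $T_j=-G(j/4)$. Given $T$, the limit is centered normal with a variance $v(T)$ that satisfies $|T_2|\le v(T)\le C|T|$. Now $T$ is a centered Gaussian vector with $\operatorname{Var}T_2=1/4$. Thus $v(T)$ is almost surely positive and takes arbitrarily small values with positive probability, so it is not constant. The limit has kurtosis greater than 3 and is not Gaussian.

If Gaussian vectors $G_n$ approximated the three quartiles with error $o_{\mathbb P}(n^{-1/4})$, the Gaussian variables $n^{1/4}\mathcal BG_n$ would converge to this limit. That is impossible. □

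## REFERENCES

[1] Ambrosio, L. and Crippa, G. (2014). Continuity equations and ODE flows with non-smooth velocity. *Proc. Roy. Soc. Edinburgh Sect. A* **144** 1191–1244.

[2] Asmussen, S. (2003). *Applied Probability and Queues*, 2nd ed. Springer, New York.

[3] Bahadur, R. R. (1966). A note on quantiles in large samples. *Ann. Math. Statist.* **37** 577–580.

[4] Berkes, I., Hörmann, S. and Schauer, J. (2009). Asymptotic results for the empirical process of stationary sequences. *Stochastic Process. Appl.* **119** 1298–1324.

[5] Berkes, I., Liu, W. and Wu, W. B. (2014). Komlós–Major–Tusnády approximation under dependence. *Ann. Probab.* **42** 794–817.

[6] Berkes, I. and Philipp, W. (1977). An almost sure invariance principle for the empirical distribution function of mixing random variables. *Z. Wahrsch. Verw. Gebiete* **41** 115–137.

[7] Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *Probab. Theory Related Fields* **178** 827–860.

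[8] Chernozhukov, V., Chetverikov, D. and Kato, K. (2014). Anti-concentration and honest, adaptive confidence bands. *Ann. Statist.* **42** 1787–1818.

[9] Comets, F., Fernández, R. and Ferrari, P. A. (2002). Processes with long memory: Regenerative construction and perfect simulation. *Ann. Appl. Probab.* **12** 921–943.

[10] Csörgő, M. and Révész, P. (1978). Strong approximations of the quantile process. *Ann. Statist.* **6** 882–894.

[11] de Bernardini, D. F., Gallesco, C. and Popov, S. (2018). On uniform closeness of local times of Markov chains and i.i.d. sequences. *Stochastic Process. Appl.* **128** 3221–3252.

[12] Dedecker, J., Merlevède, F. and Rio, E. (2013). Strong approximation results for the empirical process of stationary sequences. *Ann. Probab.* **41** 3658–3696.

[13] Dedecker, J., Merlevède, F. and Rio, E. (2014). Strong approximation of the empirical distribution function for absolutely regular sequences in $\mathbb R^d$. *Electron. J. Probab.* **19**.

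[14] Fotopoulos, S. B. and Ahn, S. K. (1994). Strong approximation of the quantile processes and its applications under strong mixing properties. *J. Multivariate Anal.* **51** 17–45.

[15] Hitsuda, M. (1968). Representation of Gaussian processes equivalent to Wiener process. *Osaka J. Math.* **5** 299–312.

[16] Huang, L., Lin, J., Wang, T. and Pang, L. (2026). The positivity barrier in empirical-to-Gaussian approximation. arXiv:2612.19842.

[17] Kiefer, J. (1970). Deviations between the sample quantile process and the sample df. In *Nonparametric Techniques in Statistical Inference* 299–319. Cambridge Univ. Press.

[18] Komlós, J., Major, P. and Tusnády, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* **32** 111–131.

[19] Kulik, R. (2007). Bahadur–Kiefer theory for sample quantiles of weakly dependent linear processes. *Bernoulli* **13** 1071–1090.

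[20] Li, X. and Wu, W. B. (2026). Sharp dependence conditions for Komlós–Major–Tusnády approximation of stationary processes. arXiv:2612.25775.

[21] Merlevède, F. and Rio, E. (2015). Strong approximation for additive functionals of geometrically ergodic Markov chains. *Electron. J. Probab.* **20**.

[22] Meyn, S. P. and Tweedie, R. L. (1993). *Markov Chains and Stochastic Stability*. Springer, London.

[23] Nelson, E. (1973). The free Markoff field. *J. Funct. Anal.* **12** 211–227.

[24] Sznitman, A.-S. and Zerner, M. (1999). A law of large numbers for random walks in random environment. *Ann. Probab.* **27** 1851–1869.

[25] Vervaat, W. (1972). Functional central limit theorems for processes with positive drift and their inverses. *Z. Wahrsch. Verw. Gebiete* **23** 245–253.

[26] Wu, W. B. (2005). On the Bahadur representation of sample quantiles for dependent sequences. *Ann. Statist.* **33** 1934–1963.

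[27] Zhai, A. (2018). A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. *Probab. Theory Related Fields* **170** 821–845.
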